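\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem*{rema*}{Remarks}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ds}{\mathrm{D}}

\begin{document}
\title[Asymptotic stability of Hill's vortex pairs]{On the asymptotic stability of Hill's vortex pairs for the axisymmetric Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two distant Hill's vortices moving away from each other are asymptotically stable for the $3$D axisymmetric Euler equations, under perturbations of their boundaries which respect the mirror symmetry. Each vortex sheds a thin tail and converges to an exact Hill's vortex of smaller radius. The data may be patches or smooth functions.
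\end{abstract}
\maketitle

\section{Introduction}
An ideal incompressible fluid filling $\RR^3$ obeys the Euler system
$$
{\rm (E)}\qquad \partial_tu+(u\cdot\nabla)u+\nabla\pi=0,\qquad {\rm div}\,u=0,\qquad u_{|t=0}=u_0.
$$
We consider axisymmetric flows without swirl, $u=u^r(t,r,z)e_r+u^z(t,r,z)e_z$. Their vorticity is $\omega=r\xi\,e_\theta$, and (E) reduces to
\begin{equation}\label{tr}
\partial_t\xi+u\cdot\nabla\xi=0.
\end{equation}
This conservation law led to the global existence theorem of Ukhovskii and Yudovich \cite{UY}. Abidi, Hmidi and Keraani \cite{AHK} reached the critical Besov spaces $B^{1+3/p}_{p,1}$ when $\xi_0\in L^{3,1}$, and Danchin \cite{Dan} treated bounded vorticities. The H\"older threshold is now known: solutions with compactly supported $C^{1/3}$ vorticity are global \cite{SWZ}, and less regular ones may blow up \cite{Elg,Shk,Chen}.

Much less is known about what the global solutions become. The available theorems give growth rates \cite{LJ,Col}, the persistence of a thin ring \cite{GJZ}, or the orbital stability of a travelling wave. The basic travelling wave is Hill's vortex \cite{Hill}, for which $\xi$ is the characteristic function of a ball. In 1978 Moffatt and Moore \cite{MM} studied perturbations of its boundary in the linear approximation. They found that the perturbation is swept to the rear, where it forms a spike. If the spike points outward the excess fluid is shed, and the vortex should return to a sphere. If it points inward, irrotational fluid is swallowed. Both behaviours are seen numerically \cite{Poz}; see also \cite{PE}.

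On the rigorous side, Choi \cite{Choi} proved that Hill's vortex is orbitally stable, and Choi and Jeong \cite{CJ1} proved that long tails can form. The closest work to ours is that of Sim \cite{Sim}, who established the orbital stability of two opposite Hill's vortices moving apart. These results rest on conserved quantities, and do not say whether the perturbation disappears. Convergence theorems for the Euler equations, such as \cite{BM,IJ}, rely on mixing near planar shear flows or point vortices. We know of none for a travelling vortex of finite energy in $\RR^3$.

The aim of this paper is to prove such a theorem for the pair of Hill's vortices.

\begin{nota}
We denote by $B(Z,a)$ the ball of centre $Ze_z$ and radius $a$, and by $u[\xi]$ the velocity whose vorticity is $r\xi e_\theta$. Hill's vortex $\one_{B(Z,a)}$ travels at the speed $Wa^2$, where $W=2/15$. For bounded, compactly supported $\xi_0$, the solution is the unique global one of \cite{UY,Dan}, for which $\xi$ is carried by a continuous flow.
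\end{nota}

\begin{Theo}\label{main}
There exist $D_0,C>0$ with the following property. Let $D\ge D_0$, and let $\xi_0$ be an axisymmetric measurable function, odd in $z$, such that
$$
\one_{B(D,1-D^{-7})}\le\xi_0\le\one_{B(D,1+D^{-7})}\qquad\text{in }\{z>0\}.
$$
Then there are $a_\infty<1$ and $z_\infty\in\RR$ such that, with $Z_t=z_\infty+Wa_\infty^2t$, for all $t\ge0$,
\begin{align*}
\|\xi(t)-\one_{B(Z_t,a_\infty)}\|_{L^1(z>Z_t/2)}&\le C(D+t)^{-2},\\
\|u(t)-u[\one_{B(Z_t,a_\infty)}]\|_{L^\infty(z>Z_t/2)}&\le C(D+t)^{-7/4}.
\end{align*}
Moreover $z_\infty=D+O(D^{-2})$ and $a_\infty=1-\big(\frac1{80}+o(1)\big)D^{-3}$ as $D\to\infty$.
\end{Theo}

\begin{rema*}
i) Equivalently, a Hill's vortex leaving a flat wall is asymptotically stable. The theorem covers the two exact balls, and all nearby patches with the same symmetry. No regularity is required of their boundaries.

ii) It also covers data $\xi_0\in C_c^\infty$. The corresponding smooth solutions converge, in the moving frame, to a velocity which is not $C^1$. Bounded sets of $B^1_{\infty,1}\subset C^1$ have their weak limits in $B^1_{\infty,1}$. Hence all the critical norms $\|u(t)\|_{B^{1+3/p}_{p,1}}$ of \cite{AHK} tend to infinity.

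iii) We do not describe the evolution of the fluid left in $|z|<Z_t/2$. Nor do we treat a single vortex in $\RR^3$. The second vortex supplies a weak axial stretching, which keeps the spike pointing outward forever. The tail of an isolated vortex produces a strain of the opposite sign, so we do not expect the same statement there.
\end{rema*}

The difficulty is that the vortex must never swallow irrotational fluid, which could then circulate inside it forever. The flux shed at the rear is only of size $t^{-4}$, so the boundary must be located pointwise to a better precision, without any control of its regularity. We use three ingredients. The first is a sharp decay estimate for the linear system of \cite{MM}. The second is a sign property: under a constant stretching, the linear spike always points outward. The third is a weighted energy estimate, valid for rough $\xi$, which bounds the distance to the linear prediction. Together they give moving barriers which the fluid crosses in one direction only.

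Section 2 collects some potential estimates and the linear theory. Theorem \ref{main} is proved in Section 3.

\section{Notation and preliminaries}
We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. We use the polar variables $\rho=|x|$ and $\mu=z/\rho=-\cos\theta$. Thus, from now on, $\theta$ is the angle measured from the \emph{rear} pole $-e_z$.

A function of $(r,z)$ is also regarded as a function on $\RR^4\times\RR$, with measure $d_5x=\pi r^2dx$. Let $\cN$ be the convolution in $\RR^5$ with $\Gamma=(8\pi^2)^{-1}|x|^{-3}$. Then $u[\xi]$ is given by
\begin{equation}\label{BS}
u^r=-r\partial_z\phi,\qquad u^z=2\phi+r\partial_r\phi,\qquad\phi=\cN\xi.
\end{equation}
Along a field of this form,
\begin{equation}\label{polar}
\dot\rho=-\partial_\mu\big((1-\mu^2)\phi\big),\qquad
\dot\mu=(1-\mu^2)\rho^{-2}\partial_\rho(\rho^2\phi).
\end{equation}
For the unit ball $B$, in its moving frame, the potential is $\phi_*=\cN\one_B-W/2$, that is,
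$$
\phi_*=\tfrac1{10}(1-\rho^2)\quad(\rho\le1),\qquad\phi_*=\tfrac1{15}(\rho^{-3}-1)\quad(\rho\ge1).
$$
We shall use two known inequalities, from \cite{AHK} and \cite{FS} respectively:
\begin{equation}\label{known}
\Big|\frac{u^r}r\Big|\lesssim\int_{\RR^3}\frac{|\xi(y)|}{|x-y|^2}dy,\qquad
\|u[\xi]\|_{L^\infty}\lesssim\|\xi\|_{L^\infty}^{1/2}\|\xi\|_{L^1}^{1/4}\|r^2\xi\|_{L^1}^{1/4}.
\end{equation}
Let $x=\rho\hat x$ and $y=\rho'\hat y$, with $\hat x,\hat y\in S^4$ and $\rho,\rho'\in[\frac12,3]$. Put $e=|\rho-1|+|\rho'-1|$. Since $|x-y|^2=\rho\rho'|\hat x-\hat y|^2+(\rho-\rho')^2$, we have $|x-y|\gtrsim|\hat x-\hat y|$ and
\begin{equation}\label{ker}
|\Gamma(x-y)-\Gamma(\hat x-\hat y)|\lesssim\Big(e+\min\Big(1,\frac{e^2}{|\hat x-\hat y|^2}\Big)\Big)|\hat x-\hat y|^{-3}.
\end{equation}
The right side is $\lesssim e|\hat x-\hat y|^{-4}$, and for fixed $e$ its integral over $S^4$ is $\lesssim e$.

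We turn to the linear problem. Let $\cK h(\hat x)=\int_{S^4}\Gamma(\hat x-\hat y)h(\hat y)d\hat y$. By \eqref{polar}, a small displacement $\rho=1+h(t,\mu)$ of the boundary of $B$ formally satisfies
$$
\partial_th=\cA h:=\partial_\mu\big[(1-\mu^2)(\tfrac15h-\cK h)\big].
$$
Let $C_l=P'_{l+1}$, where $P_l$ are the Legendre polynomials; thus $C_0=1$, $C_1=3\mu$, and $C_{-1}=0$. Put
$$
\alpha_l=\frac{(l+1)(l+2)}{2l+3},\qquad\gamma_l=\frac15-\frac1{2l+3},\qquad
\beta_l=\alpha_l\gamma_l=\frac{l-1}{10}\Big(1-\frac1{(2l+3)^2}\Big).
$$
The $C_l$ are orthogonal for $(1-\mu^2)d\mu$, with square norm $2\alpha_l$. They satisfy $\cK C_l=C_l/(2l+3)$ and
\begin{equation}\label{leg}
(1-\mu^2)C_l=\alpha_l(P_l-P_{l+2}),\qquad\partial_\mu\big((1-\mu^2)C_l\big)=-\alpha_l(C_{l+1}-C_{l-1}).
\end{equation}
For $h=\sum h_lC_l$ we obtain $(\cA h)_l=\beta_{l+1}h_{l+1}-\beta_{l-1}h_{l-1}$, the system of \cite{MM} (the last term is absent for $l=0$). Let $\Pi$ be the projection on the modes $l\ge2$. Since $\beta_1=0$, we have $\Pi\cA=\Pi\cA\Pi$. Finally, set
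$$
R=R(t,\mu)=(1+\mu+e^{-2t/5})^{1/2}\approx\theta+e^{-t/5}.
$$

\begin{prop}\label{decay}
Let $k$ solve $\partial_tk=\Pi\cA k$ with a polynomial datum $k(0)=\Pi k(0)$. Then, $\nabla$ being the gradient on the sphere,
$$
|\nabla^ik|+|\nabla^i(\tfrac15-\cK)k|\lesssim R^{-2-i}\big(e^{-t/5}/R\big)^{1/4},\qquad i=0,1.
$$
\end{prop}
\begin{proof}
Put $g_l=(-1)^l\beta_lk_l$. Then $k=\sum_{l\ge2}\beta_l^{-1}g_lC_l(\cos\theta)$, and
\begin{equation}\label{g}
\dot g_l=\beta_l(g_{l-1}-g_{l+1}),\qquad g_1=0.
\end{equation}
As $\beta_l$ grows linearly, this system is globally solvable in rapidly decreasing sequences. Let $\Delta g_l=g_{l+1}-g_l$. Then $\dot g_l=-\beta_l(\Delta g_l+\Delta g_{l-1})$, and the cross terms cancel in
$$
\frac d{dt}\sum_{l\ge1}(\Delta g_l)^2=-2\sum_{l\ge1}\Delta\beta_l\,(\Delta g_l)^2.
$$
Since $10\Delta\beta_l\ge1-l(2l+5)^{-2}\ge39/40$, we get $\sum(\Delta g_l)^2\lesssim e^{-0.19t}$.

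For $j\ge1$ and $p\ge-1$ let $N_{j,p}=\sum_{l\ge2}l^{2j-1+p}|\Delta^jg_l|^2$, and write $E=\Delta^jg$. The Leibniz formula gives
$$
\dot E_l=\beta_l(E_{l-1}-E_{l+1})-j\Delta\beta_l(E_l+E_{l+1})+\sum_{i=2}^jO(l^{-1-i})\big(|\Delta^{j-i+1}g_{l+i-1}|+|\Delta^{j-i+1}g_{l+i}|\big).
$$
After a summation by parts, the leading part of $\dot N_{j,p}$ is
$$
\frac15\sum l^{2j-1+p}\big((j+p)E_lE_{l+1}-jE_l^2\big).
$$
Therefore
\begin{equation}\label{N}
\dot N_{j,p}\le\frac p5N_{j,p}+C\sum_{i=1}^jN_{i,p-1}+Ce^{-0.19t}.
\end{equation}
We have $N_{j,p-1}\le\epsilon N_{j,p}+C_\epsilon e^{-0.19t}$ for any $\epsilon>0$. An induction on $j$ thus yields $N_{j,-0.9}\lesssim e^{-0.17t}$. Using \eqref{N} again, we find successively $N_{j,p}\lesssim e^{pt/5}$ for $p=-\frac12,\frac12,\frac32,\dots$ By the Sobolev inequality on dyadic blocks,
\begin{equation}\label{symb}
|\Delta^jg_l|\lesssim l^{-j}(le^{-t/5})^{1/4}(1+le^{-t/5})^{-M}\qquad\text{for all }j,M.
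\end{equation}
The case $j=0$ follows from $j=1$ by summing from $l=1$ or from infinity.

Multiplying $\sum(2l+3)c_lC_l(\cos\theta)$ by $1-\cos\theta$ replaces $c_l$ by $-(l\Delta^2c_{l-1}+3\Delta c_l)/(2l+3)$. This lowers the order of a symbol by two. Moreover $|\nabla^iC_l|\lesssim l^{2+2i}|\sin\theta|^i$ and $|\nabla^iC_l|\lesssim l^{2+i}$. Hence the part $k_N$ of $k$ smoothly localized to $l\approx N$ satisfies
$$
|\nabla^ik_N|\lesssim N^{2+i}(Ne^{-t/5})^{1/4}(1+Ne^{-t/5})^{-M}(1+N\theta)^{-M}.
$$
Summing over dyadic $N$ gives the estimate for $k$. The same proof applies to $(\frac15-\cK)k$, because $\gamma_l$ is a symbol of order zero.
\end{proof}

The next result is the sign property.

\begin{prop}\label{pos}
Let $k$ be as above, with $k(0)=C_2$. There is $R_0>0$ such that
$$
\int_0^sk(t,\mu)\,dt\gtrsim R(s,\mu)^{-2}\qquad\text{whenever }R(s,\mu)\le R_0.
$$
\end{prop}
\begin{proof}
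Put $f_n(\tau)=\int_0^{10\tau}g_{n+1}dt$ for $n\ge1$, and $f_0=1$. Then
$$
(1+e_n)f_n'=n(f_{n-1}-f_{n+1}),\qquad e_n=\frac1{4(n+2)(n+3)}.
$$
Differentiating this system gives the two energy estimates
$$
\sum_{n\ge1}\frac{(f_n')^2}n\le1,\qquad\sum_{n\ge1}(f_n')^2\le e^{2\tau}.
$$
Indeed, $\sum(1+e_n)(f_n')^2/n$ is conserved, and the derivative of $\sum(1+e_n)(f'_n)^2$ is $2\sum f'_nf'_{n+1}$.

For $0<\varphi<\pi$ let $Y(\tau,\varphi)=\sin\varphi\sum f_n\sin n\varphi$. A direct computation gives
$$
\partial_\tau Y-2\sin\varphi\,\partial_\varphi Y=(1-\mathcal E)\sin^2\varphi,\qquad
\mathcal E=\sum e_nf_n'\frac{\sin n\varphi}{\sin\varphi}.
$$
Since $\sum n^2e_n^2\le\frac1{16}\sum(n+5)^{-2}\le\frac1{80}$, the Cauchy--Schwarz inequality yields
$$
|\mathcal E|\le\tfrac18\min(e^\tau,1/\sin\varphi).
$$
The characteristics are $\tan(\varphi/2)=e^{-2(\tau-\tau_0)}$, on which $\sin\varphi=1/\cosh2(\tau-\tau_0)$. We integrate along them from $Y(0)=0$, up to a point where $R_\varphi:=\varphi+e^{-2\tau}$ is small.

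If $\tau_0\ge0$, then $Y\ge\frac12\tanh2(\tau-\tau_0)-\frac\pi{16}\ge\frac14$. If $\tau_0\le0$, put $S=1/\cosh2\tau_0$. At time $\tau'$ we have $Se^{-2\tau'}\le\sin\varphi\le2Se^{-2\tau'}$, so that $Y\ge S^2\big(\frac14(1-e^{-4\tau})-\frac16\big)$. In both cases
\begin{equation}\label{Y}
Y\gtrsim\min(1,\varphi e^{2\tau})^2\approx\varphi^2/R_\varphi^2.
\end{equation}
Take $\tau=s/10$. By \eqref{leg} and the Mehler--Dirichlet formula for $P_l$,
$$
\sin^2\theta\int_0^sk\,dt=\frac{2\sqrt2}\pi\int_0^\theta\frac{\sin\varphi}{\sqrt{\cos\varphi-\cos\theta}}\sum_{n\ge1}\Big(5+\frac{25}{2n}\Big)f_n\sin\big((n+\tfrac52)\varphi\big)\,d\varphi.
$$
Integrating \eqref{symb} in time gives $|\Delta^jf_n|\lesssim n^{-j}(1+ne^{-2\tau})^{-M}$. Summation by parts on dyadic blocks then shows that
$$
\Big|\sum f_ne^{in\varphi}\Big|\lesssim\frac1{R_\varphi},\qquad
\Big|\sum\frac{f_n}n\sin\big((n+\tfrac52)\varphi\big)\Big|\lesssim\frac\varphi{R_\varphi}.
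$$
So the series under the integral equals $5Y/\sin\varphi+O(\varphi/R_\varphi)$. By \eqref{Y} it is $\gtrsim\varphi/R_\varphi^2$ when $R_\varphi$ is small. Since $R_\varphi\lesssim R(s,\mu)$, the integral is $\gtrsim\theta^2R(s,\mu)^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}
The solution remains odd in $z$, with $0\le\xi\le1$ in $\{z>0\}$. We follow the upper vortex by its position $Z(t)$ and its radius $a(t)$, and we set
$$
x=Ze_z+ay,\qquad ds=a\,dt,\qquad m=Z^{-4},\qquad L=\log(1/m).
$$
From now on $\rho,\mu,\theta,r$ and $\cN$ refer to the variable $y$, unless otherwise stated, and $R=R(s,\mu)$. We write $X\preceq Y$ for $X\le CL^CY$, and $O_\preceq$ in the same sense. The symbol $o(1)$ denotes a quantity which tends to $0$ as $D\to\infty$, uniformly in time. Note that $m$ varies slowly: $|\frac d{ds}\log m|\lesssim m^{1/4}$ as long as $\dot Z$ is bounded and $a\approx1$.

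In the variable $y$ we decompose
$$
\xi=\one_B+H+\xi^e,\qquad\xi^e=\xi\one_{\{z<Z/2\}},\qquad\phi^e=\cN\xi^e.
$$
Define $\sigma$ and $c$ by $\dot a=a^2\sigma$ and $\dot Z=a^2(W+2\phi^e(0)+c)$. Then $\xi$ is transported, in the time $s$, by the field $U$ obtained by adding $-\sigma y$ to the field \eqref{BS} of the potential
$$
\Phi=\phi_*+\phi',\qquad\phi'=\cN H+\phi^e-\phi^e(0)-c/2.
$$
We denote by $\Ds=\partial_s+U\cdot\nabla$ the material derivative. By \eqref{polar},
\begin{equation}\label{Lam}
\Ds\mu=(1-\mu^2)\Lambda,\qquad\Lambda=-\tfrac15+O(|\rho-1|+|\phi'|+|\nabla\phi'|)\quad\text{for }\tfrac12\le\rho\le3.
\end{equation}

Fix $\zeta\in C_c^\infty(\frac12,\frac32)$, with $0\le\zeta\le1$ and $\zeta=1$ on $[\frac34,\frac54]$, and let
$$
\bar H(s,\mu)=\int\zeta H\rho^2d\rho=\sum H_lC_l.
$$
We determine $(Z,a)$ by $Z(0)=D$, $a(0)=1$ and
\begin{equation}\label{mod}
\frac{dH_0}{ds}=-H_0,\qquad\frac{dH_1}{ds}=-H_1.
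\end{equation}
The numbers $H_0,H_1$ are $C^1$ functions of $(t,Z,a)$, smooth in $(Z,a)$. Their Jacobian in $(Z,a)$ is invertible when $\zeta H$ is small in $L^1$. So \eqref{mod} is an ordinary differential equation for $(Z,a)$.

We use a continuity argument. Let $\Sigma=\Sigma_0\cup\Sigma_1$, where
$$
\Sigma_0=\{y_3\ge-2,\ \rho\ge1-m^{1/3},\ R^2|\rho-1|\le Lm\},\qquad
\Sigma_1=\{y_3\le-2,\ r^2\le Lm\}.
$$
We assume that, on some time interval starting at $0$,
\begin{equation}\label{boot}
H=0\ \text{ outside }\Sigma,\qquad|a-1|\le1/D,\qquad|\dot Z-W|\le1/D.
\end{equation}
We shall improve these bounds. The estimates on $\sigma$ and $c$ below do not use the last bound at $t=0$, so \eqref{boot} holds initially. We shall need the two scales
$$
\lambda=m^{3/10},\qquad\kappa=m^\delta\quad(\delta=10^{-3}),
$$
and the function $d=R+m^{1/3}$.

\begin{prop}\label{fields}
{\rm i)} In the original variables, $\int_{z>0}(1+r^2)|\xi-\one_{B(Z,a)}|dx=o(1)$.

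{\rm ii)} In $C^1(|y|\le3)$ we have $\phi^e-\phi^e(0)=\sum_{l=1}^4F_l\rho^lC_l(\mu)+O(m^2)$, where
$$
|F_l|\lesssim Z^{-3-l},\qquad F_1=(1+o(1))\,m/240.
$$

{\rm iii)} If $|g|\le1$ and $g=0$ outside $\Sigma$, then $|\cN g|+d|\nabla\cN g|\preceq m/d$ on $\Sigma_0$. If moreover $g$ is supported in $\{R\le2\lambda\}\cup\Sigma_1$, then $|\cN g|+R|\nabla\cN g|\preceq m^{8/5}R^{-3}$ on $\Sigma_0\cap\{R\ge\lambda\}$.
\end{prop}
\begin{proof}
i) The integral $\int_{z>0}\xi\,dx$ is conserved. As observed in \cite{CJ2}, the impulse decreases:
$$
\frac d{dt}\int_{z>0}r^2\xi\,dx=2\int_{z>0}u^r\,r\xi\,dx=-\int_{z=0}|u|^2\le0.
$$
By \eqref{boot}, $\xi=1$ on $B(Z,a)$ outside a set of measure $o(1)$, and $a=1+o(1)$. The claim follows.

ii) The function $\phi^e$ is harmonic for $|y|<Z/3$, and $\xi^e$ has bounded mass in $\RR^5$. This gives the expansion. By i), the derivative $3F_1=\partial_{y_3}\phi^e(0)$ is, up to $o(m)$, that of the potential $-\frac1{15}|y+2Za^{-1}e_z|^{-3}$ of the mirror ball. The latter derivative is $a^4m/80$.

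iii) The set $\Sigma_0\cap\{R\le\ell\}$ has measure $\preceq m\ell^2$ in $\RR^5$. For $\ell\ge m^{1/3}$, its part where $R\approx\ell$ is a layer of thickness $\preceq m/\ell^2$ and diameter $\lesssim\ell$. At a point where $d\approx\ell$, this layer contributes $\preceq m/\ell$ to $\cN g$ and $\preceq m/\ell^2$ to $\nabla\cN g$. At the other points its contributions are $\preceq m\ell^2\max(\ell,d)^{-3}$ and $\preceq m\ell^2\max(\ell,d)^{-4}$. The remaining part of $\Sigma$ lies in a cylinder $r\lesssim m^{1/3}$, so it contributes $\lesssim m^{2/3}$ and $\lesssim m^{1/3}$ everywhere. Where $R\gg m^{1/3}$ we use instead its measure, which is $\preceq m^{5/3}$ in $\Sigma_0$ and $\preceq m^2$ per unit length in $\Sigma_1$. Summing over dyadic $\ell$ gives both statements, since $m\lambda^2=m^{8/5}$.
\end{proof}

Let $F=\sum_{l=1}^4F_lC_l$. We define the linear prediction $h=\Pi h$ by
$$
\partial_sh=\Pi\big[\cA h-\partial_\mu((1-\mu^2)F)\big],\qquad h(0)=0.
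$$
By \eqref{leg} this can be written
\begin{equation}\label{h}
\partial_sh=\cA h-\partial_\mu((1-\mu^2)F)-\sigma_0-c_0\mu,\quad
\sigma_0=-\alpha_1F_1,\quad c_0=3(\beta_2h_2-\alpha_2F_2).
\end{equation}

\begin{prop}\label{prof}
We have $|h|\lesssim mR^{-2}(1+|\log R|)^4$ everywhere. Moreover,
$$
|h|+R|\nabla h|\lesssim mR^{-2}\quad\text{if }R\ge m,\qquad h\gtrsim mR^{-2}\quad\text{if }m\le R\le R_0.
$$
\end{prop}
\begin{proof}
We use Duhamel's formula. The contribution of $F_1$ is $\alpha_1\int_0^sF_1(s-t)k(t)dt$, with $k(0)=C_2$. The other contributions have the same form, with other polynomial data and with $|F_l|\lesssim Z^{-5}$.

We have $m(s-t)\le(1+t)^4m(s)$, so the first bound follows from Proposition \ref{decay}. If $R\ge m$, the times $t\ge Z(s)^{1/2}$ contribute less than any power of $m$. For the other times $m(s-t)=(1+o(1))m(s)$. Also
$$
\int_0^sR(t,\mu)^{-2-i}\big(e^{-t/5}/R(t,\mu)\big)^{1/4}dt\lesssim R(s,\mu)^{-2-i}.
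$$
This gives the second bound, and shows that $h=\frac m{200}\int_0^sk\,dt+o(1)\,mR^{-2}$. Proposition \ref{pos} gives the third.
\end{proof}

We first compare $\bar H$ and $h$ in a weak sense.

\begin{prop}\label{mom}
We have $|\sigma-\sigma_0|+|c-c_0|\preceq m^{7/4}$, and $|H_l-h_l|\preceq m^{7/4}$ for each fixed $l$.
\end{prop}
\begin{proof}
Let $T(\mu)$ be smooth, with
\begin{equation}\label{T}
|T|+(1-\mu^2)|T'|\le(1+\mu)(1-\mu)^{-1/8}.
\end{equation}
We claim that
\begin{equation}\label{weak}
\frac d{ds}\int\bar HT\,d\mu=\int T\big[\cA\bar H-\partial_\mu((1-\mu^2)F)-\sigma-c\mu\big]d\mu+O_\preceq\big(m^2+m|\sigma|+m|c|\big),
\end{equation}
where $\cA\bar H$ is understood as a distribution. Since ${\rm div}\,U=-3\sigma$,
$$
\frac d{ds}\int H\zeta T\,dy=\int H\big(U\cdot\nabla(\zeta T)-3\sigma\zeta T\big)dy+\int_{\partial B}T\,U\cdot n.
$$
We have $\int_{\Sigma_0}(1-\mu)^{-1/8}dy\preceq m$. On $\Sigma_0$, \eqref{Lam} and Proposition \ref{fields} give $(1+\mu)|\Lambda+\frac15|\preceq m+|c|$. Where $\zeta'\ne0$ in $\Sigma_0$ we have $1+\mu\preceq m$. So the first integral is $-\frac{2\pi}5\int\bar H(1-\mu^2)T'd\mu$, up to the error in \eqref{weak}.

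By \eqref{polar}, the second integral is $2\pi\int\big((1-\mu^2)T'\phi'-\sigma T\big)d\mu$ at $\rho=1$. It remains to replace $\cN H$ by $\cK\bar H$ in $\phi'$. The error is at most $C\int_{S^4}(1-\mu)^{-9/8}|\cN H-\cK\bar H|d\hat x$. On $S^4$ the weight $(1-\mu)^{-9/8}$ is a power $-9/4>-4$ of the distance to a point, so it dominates its maximal function. By \eqref{ker}, the error is therefore
$$
\lesssim\int_{\Sigma_0}|\rho-1|(1+\mu)(1-\mu)^{-1/8}dy+\int_{\Sigma_1}\rho^{-3}d_5y\preceq m^2.
$$
This proves \eqref{weak}.

Initially $|\bar H|\lesssim D^{-7}=m^{7/4}$. By \eqref{mod}, $|H_0|+|H_1|\lesssim m^{7/4}$ at all times. Taking $T=(1-\mu^2)C_l$ with $l=0,1$ in \eqref{weak}, we get
$$
|\sigma+\alpha_1F_1|+|c-3(\beta_2H_2-\alpha_2F_2)|\preceq m^{7/4}+m|\sigma|+m|c|.
$$
Since $|H_2|\preceq m$, it follows that $|\sigma|+|c|\preceq m$. The error in \eqref{weak} is thus $\preceq m^2$.

Now fix $l\ge2$ and a time $s_1$. Let $k$ solve $\partial_tk=\Pi\cA k$ with $k(0)=C_l$, and put
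$$
T(s,\mu)=(1-\mu^2)\big[(\tfrac15-\cK)k\big](s_1-s,-\mu).
$$
By \eqref{g}, $T$ solves the adjoint equation $\int(\psi\,\partial_sT+T\cA\psi)d\mu=0$ for all $\psi$. It is orthogonal to $1$ and $\mu$. By Proposition \ref{decay}, it satisfies \eqref{T} up to a factor $Ce^{-(s_1-s)/20}$. Subtracting \eqref{h} from \eqref{weak} and integrating in time, we get
$$
|H_l-h_l|(s_1)\preceq e^{-s_1/20}m(0)^{7/4}+\int_0^{s_1}e^{-(s_1-s)/20}m^{7/4}ds\preceq m(s_1)^{7/4}.
$$
The case $l=2$ gives the bound on $c-c_0$.
\end{proof}

In particular,
\begin{equation}\label{phip}
|\phi'|+d|\nabla\phi'|\preceq m/d\quad\text{on }\Sigma_0,\qquad|\sigma|\lesssim m.
\end{equation}
Wherever $\rho=1+o(1)$ in $\Sigma_0$, and in particular where $R\ge\lambda$, we have $\Lambda=-\frac15+o(1)$, and so
\begin{equation}\label{DR}
\Ds\log R^2=-\frac{(1-\mu^2)+2e^{-2s/5}}{5R^2}+o(1)\le-\frac{1-\mu}5+o(1).
\end{equation}

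We now make the comparison pointwise. Put
$$
G=1+h-\rho,\qquad\eta=(\xi-\one_{\{G>0\}})\one_{\Sigma_0\cap\{R\ge\lambda\}},\qquad\eta_1=\eta\one_{\{R\ge2\lambda\}}.
$$

\begin{prop}\label{point}
On $\Sigma_0\cap\{R\ge\kappa\}$ we have $|\Ds G+\frac{2\mu}5G|\preceq m^{1+8\delta}$.
\end{prop}
\begin{proof}
\emph{Step 1: the equation for $G$.} We show that on $\Sigma_0\cap\{R\ge\lambda\}$,
\begin{equation}\label{DG}
\Ds G=-\tfrac{2\mu}5G+v+\cR,\qquad v=\partial_\mu\big((1-\mu^2)\cN\eta_1\big),\qquad|\cR|\preceq m^{8/5}R^{-3}.
\end{equation}
We have $\Ds G=\partial_sh+(1-\mu^2)\Lambda\partial_\mu h+\partial_\mu((1-\mu^2)\Phi)+\sigma\rho$. Insert \eqref{h} and $\phi_*=-\frac15(\rho-1)+O((\rho-1)^2)$. By \eqref{Lam}, \eqref{phip} and Propositions \ref{fields}--\ref{mom},
$$
\Ds G=-\tfrac{2\mu}5G+\partial_\mu\big((1-\mu^2)(\cN H-\cK h)\big)+O_\preceq(m^2R^{-4}+m^{7/4}).
$$
The last term is admissible, since $R\ge\lambda$.

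Fix a smooth nondecreasing $\vartheta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\tilde h=\vartheta(4R/\lambda)h$ and $\chi=\one_{\{\rho<1+\tilde h\}}$. By Proposition \ref{fields} iii), the function $H-(\chi-\one_B)-\eta_1$ gives an admissible contribution. So does $\cK(h-\tilde h)$, because $h-\tilde h$ has mass $\preceq m\lambda^2$ on $S^4$ and lies at distance $\gtrsim R$. It remains to bound $|\Psi|+R|\partial_\theta\Psi|$, where $\Psi=\cN(\chi-\one_B)-\cK\tilde h$.

At a given point, $\partial_\theta$ coincides with a generator $\Omega$ of rotations of $\RR^5$. It commutes with $\cN$ and $\cK$, and
$$
\Omega\cN\chi(x)=\int_{S^4}\Gamma\big(x-(1+\tilde h)\hat y\big)(1+\tilde h)^4\,\Omega\tilde h\,d\hat y.
$$
Thus \eqref{ker} applies to both $\Psi$ and $\Omega\Psi$. Write $R'$ for the value of $R$ at $\hat y$. The densities are $\lesssim m/R'^2$ and $\lesssim m/R'^3$ respectively, $R'\ge\lambda/4$, and $e\preceq m/\min(R,R')^2$. The region $R'\approx R$ contributes $\preceq m^2R^{-4}$ to $|\Psi|+R|\Omega\Psi|$. Elsewhere we use the bound $e|\hat x-\hat y|^{-4}$. A dyadic region $R'\gg R$ contributes $\preceq m^2R^{-4}$, and a dyadic region $R'\ll R$ contributes $\preceq m^2R^{-3}/R'$. This proves \eqref{DG}.

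\emph{Step 2: a weighted energy.} Define
$$
w=\Big(\frac{R^2}{1-\mu}\Big)^{3/2},\qquad b=(1-\mu^2)\,w\,\vartheta(R/\lambda),\qquad\cD=\int b\,|G|\,|\eta|\,dy.
$$
Let $n(\mu)=\int|\eta|d\rho$. Since $|\eta|\le1$, we have $\int|G||\eta|d\rho\ge n^2/4$. As $w^{-1}$ is integrable on $S^4$, it follows that
\begin{equation}\label{n}
\int b\,n^2d\mu\lesssim\cD,\qquad\Big(\int_{\{R\ge2\lambda\}}n\,d\hat y\Big)^2\lesssim\int_{\{R\ge2\lambda\}}w\,n^2d\hat y\lesssim\cD.
\end{equation}
Because $0\le\xi\le1$, we have $|G||\eta|=G_+(1-\xi)+G_-\xi=-G\eta$. Its material derivative is $-\eta\,\Ds G$. By \eqref{Lam} and \eqref{DR}, $R/\lambda$ decreases along the flow where $\vartheta'\ne0$, and $\Ds b\le(\frac{2\mu-3}5+o(1))b$. Hence \eqref{DG} yields
$$
\frac{d\cD}{ds}\le-\frac12\cD-\int b\,\eta\,(v+\cR)\,dy.
$$
On $\{\lambda\le R\le2\lambda\}$ we have $|v|\preceq m/\lambda\approx m^{8/5}R^{-3}$, by Proposition \ref{fields}. Also $\int bR^{-6}d\mu\lesssim1$. Therefore
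\begin{equation}\label{dD}
\frac{d\cD}{ds}\le-\frac12\cD+|Q|+O_\preceq(m^{8/5})\,\cD^{1/2},\qquad Q=\int b\,\eta_1v\,dy.
\end{equation}

\emph{Step 3: the quadratic term.} We claim that for each $\epsilon>0$ and $D$ large,
\begin{equation}\label{Q}
|Q|\le\epsilon\cD+O_\preceq(m^{16/5}).
\end{equation}
In $\RR^5$ let $A=w\rho^{-1}(e_z-\mu\hat y)$. Then
$$
\pi Q=\int\eta_1\big(A\cdot\nabla-2\mu w\rho^{-2}\big)\cN\eta_1\,d_5y.
$$
We symmetrize the kernel, as in \cite{Del}. The first term becomes $\frac12(A(x)-A(y))\cdot\nabla\Gamma(x-y)$. We have $|A|\lesssim w\sin\theta$ and $|\nabla A|\lesssim w$, and hence $|A(x)-A(y)|\lesssim(w(x)+w(y))|x-y|$. So
$$
Q=\iint q(x,y)\eta_1(x)\eta_1(y)\,d_5x\,d_5y,\qquad|q|\lesssim(w(\hat x)+w(\hat y))|\hat x-\hat y|^{-3}.
$$
Consider on $S^4$ the kernel
$$
\mathsf K(\hat x,\hat y)=\Big(\sqrt{w(\hat x)/w(\hat y)}+\sqrt{w(\hat y)/w(\hat x)}\Big)|\hat x-\hat y|^{-3},
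$$
and the test function $\mathsf p=\sin^{-2}\theta$. Near a pole, $\sqrt w$ varies at most like the power $3/2$ of the distance to it. Splitting according to whether $\hat y$ is much closer to the pole than $\hat x$, comparably close, or farther, we find uniformly in $s$
$$
\int_{S^4}\mathsf K(\hat x,\hat y)\mathsf p(\hat y)d\hat y\lesssim(\sin\theta)^{1/2}\,\mathsf p(\hat x).
$$
Now restrict $\mathsf K$ to the set where $\hat x$ and $\hat y$ are close, or one of them is close to a pole. The factor $(\sin\theta)^{1/2}$ and Schur's test show that its norm on $L^2(S^4)$ tends to $0$ as this set shrinks. By \eqref{n}, we may remove this part of $q$ with a continuous cutoff, at a cost $\epsilon\cD/2$.

What remains of $q$ is equicontinuous, uniformly in $s$, and $\rho=1+o(1)$ on the support of $\eta_1$. After averaging over rotations about the axis, it is uniformly close to a polynomial in $(\mu,\mu')$, whose degree and coefficients are bounded in terms of $\epsilon$. By \eqref{n} again, \eqref{Q} reduces to the bound
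$$
\Big|\int\eta_1(1-\mu^2)C_l\,dy\Big|\preceq m^{8/5}\qquad\text{for each fixed }l.
$$
For $R\ge2\lambda$ we have $\int\eta_1\rho^2d\rho=\bar H-h+O(h^2)$. In the region $R\le2\lambda$, both $\bar H$ and $h$ have mass $\preceq m\lambda^2$ on $S^4$. So this bound follows from Proposition \ref{mom}, and \eqref{Q} is proved.

Since $\cD(0)\lesssim D^{-14}$, \eqref{dD} and \eqref{Q} give
\begin{equation}\label{Dbound}
\cD\preceq m^{16/5}.
\end{equation}

\emph{Step 4: the bound on $v$.} The function $v$ is, up to sign, a component of $u[\eta_1]$. Integrating the Biot--Savart law around the axis gives
$$
|v|\lesssim\iint\frac{|\eta_1|\sin\theta'}{\rm dist}\,d\rho'd\theta',
$$
where ${\rm dist}$ is the distance in the meridian plane. Let $\theta_0=m^{10\delta}$. For $\theta'\ge\theta_0$ we have $b\,|d\mu|\gtrsim\theta_0^4\sin^2\theta'd\theta'$ on the support of $\eta_1$. Splitting at ${\rm dist}=\ell:=m^{16/15}$, we see that this region contributes
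$$
\lesssim\ell+\ell^{-1/2}\theta_0^{-2}\cD^{1/2}\preceq m^{16/15-20\delta}.
$$
Consider the region $\theta'\le\theta_0$. If $e^{-s/5}\ge\kappa/4$, the support of $\eta_1$ has thickness $\preceq m/\kappa^2$, and the contribution is $\preceq\theta_0m/\kappa^2=m^{1+8\delta}$. Otherwise the region is at distance $\gtrsim\kappa$ from our point. By \eqref{n}, its contribution is then $\lesssim\kappa^{-4}\cD^{1/2}$. Hence $|v|\preceq m^{1+8\delta}$, and \eqref{DG} concludes the proof.
\end{proof}

We can now show that the vortex swallows no exterior fluid.

\begin{prop}\label{bar}
In $\{y_3\ge-2\}$, the function $H$ is supported in
$$
\{R^2|\rho-1|\le Cm,\ \ \rho\ge1-Cm/\kappa^2\}.
$$
\end{prop}
\begin{proof}
Put $\varepsilon=m^{1+5\delta}$, $p=-\phi_*$ and $P=(r^2+e^{-2s/5})^{1/2}$. We define two moving subsets $K^-$ and $K^+$ of $\{y_3\ge-2\}$ by
$$
\begin{array}{lll}
\text{for }R\ge\kappa:&K^-=\{G\ge\varepsilon R^{-4}\},&K^+=\{G\ge-\varepsilon R^{-4}\},\\[3pt]
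\text{for }R<\kappa:&K^-=\{p\le c_-m/(\kappa d)\},\quad&K^+=\{P^2p\le m(c_+-P^{1/4})\}.
\end{array}
$$
The constants $c_\pm>0$ will be chosen below. The surfaces defined by equality lie in $\Sigma_0$. At $s=0$ we have $R\ge1$ and $h=0$, so that $\xi=1$ on $K^-$ and $\xi=0$ on $\{y_3\ge-2\}\setminus K^+$.

We show that no trajectory enters $K^-$, and that none leaves $K^+$ except through the plane $y_3=-2$. By Proposition \ref{fields} i) and \eqref{known}, the velocity differs by $o(1)$ from that of Hill's vortex, so this plane is crossed only downward. The two properties of $\xi$ then persist, and they imply the proposition. It suffices to check strict inequalities on each piece of the boundary.

\emph{The region $R\ge\kappa$.} By \eqref{DR}, $\Ds(\varepsilon R^{-4})\ge(\frac25(1-\mu)-o(1))\varepsilon R^{-4}$. By Proposition \ref{point}, at a point where $\pm G=\varepsilon R^{-4}$,
$$
\Ds(\pm G-\varepsilon R^{-4})\le-(\tfrac25-o(1))\varepsilon R^{-4}<0.
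$$
These are the required signs.

\emph{The junction $R=\kappa$.} Here $\varepsilon R^{-4}=o(1)\,m/\kappa^2$. By Proposition \ref{prof}, $h\approx m/\kappa^2$; in particular $h$ is \emph{positive}. We also have $p\approx\rho-1$ for $1\le\rho\le3$, and $P\approx R$. So we can fix $c_-$ small and $c_+$ large such that, on $R=\kappa$, the second definition gives a smaller $K^-$ and a larger $K^+$ than the first. The definitions differ only where $\rho=1+o(1)$. There $R/\kappa$ decreases along the flow, by \eqref{DR}. Hence the junction is crossed in the right direction.

\emph{The region $R<\kappa$.} At the points of $\Sigma_0$ in this region with $\rho\ge1$, put $\nu=\partial_{y_3}\phi_*=|\mu|/(5\rho^4)$. Then $\frac1{200}\le\nu\le\frac15$. By \eqref{BS} and \eqref{phip},
\begin{equation}\label{cap}
\Ds r=-\big(\nu+O_\preceq(m^{1/3})\big)r,\qquad\Ds p=2\nu p+O_\preceq(m/d).
\end{equation}
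On the boundary of $K^-$ we have $\rho=1+o(1)$. Hence $\nu=\frac15+o(1)$ and, by the equality in \eqref{DR}, $\Ds\log d\ge-\frac15-o(1)$. Therefore
$$
\Ds\Big(p-\frac{c_-m}{\kappa d}\Big)\ge\Big(\frac15-o(1)\Big)\frac{c_-m}{\kappa d}-O_\preceq\Big(\frac md\Big)>0.
$$
On the boundary of $K^+$, \eqref{cap} and $\nu\le\frac15$ give $\Ds(P^2p)\le O_\preceq(m^{4/3}+mP)$. They also give $\Ds P\le-P/300$. Consequently
$$
\Ds\big(P^2p-m(c_+-P^{1/4})\big)\le-\frac{mP^{1/4}}{1200}+O_\preceq(m^{5/4}+mP).
$$
Since $p\le\frac1{15}$, we have $m^{1/2}\lesssim P\lesssim\kappa$ on this boundary. So the right side is negative.
\end{proof}

It remains to follow the fluid which has crossed the plane $y_3=-2$.

\begin{prop}\label{wake}
In the region $\{y_3\le-2,\ z\ge0.45Z\}$, the function $\xi$ is supported in $\{r^2\le Cm\}$.
\end{prop}
\begin{proof}
We use the original variables. In the region $\{z\ge0,\ y_3\le-2\}$, the velocity of the upper ball is at most $a^2W/8$. The rest of the velocity is $o(1)$, by Proposition \ref{fields} i) and \eqref{known}. Thus $|u|\le\dot Z/7$ in this region.

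Consider a particle with $\xi>0$ which crosses the plane at time $t_0$, and put $Z_0=Z(t_0)$. By Proposition \ref{bar}, $r(t_0)^2\lesssim Z_0^{-4}$. At later times,
\begin{equation}\label{z}
|z(t)-Z_0|\le3+\tfrac17(Z(t)-Z_0).
\end{equation}
Suppose that $z(t_1)\ge0.45Z(t_1)$. Then $Z(t_1)\le3Z_0$, and $z(t)\ge\frac23Z_0$ on $[t_0,t_1]$. We bound $u^r/r=-\partial_z\cN\xi$ at the particle during this interval, by splitting $\xi$ into three parts.

The first part is the vorticity in $\{y_3\ge-2\}$. Its distance to the particle grows linearly, so it contributes $\lesssim(1+t-t_0)^{-4}$.

The second part is the vorticity in $\{z<0\}$, together with that which crossed the plane while $Z\le Z_0/10$. By \eqref{z} it lies in $\{z\le0.6Z_0\}$. It has bounded mass in $\RR^5$, so it contributes $\lesssim Z_0^{-4}$.

The third part is the vorticity which crossed the plane later. By Proposition \ref{bar}, the flux of vortical fluid through the plane is $\lesssim Z^{-4}$. So this part occupies a volume $\lesssim Z_0^{-3}$. By \eqref{known} it contributes $\lesssim Z_0^{-1}$.

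Since $t_1-t_0\lesssim Z_0$, we get $\int_{t_0}^{t_1}|u^r/r|dt\lesssim1$. Hence $r(t_1)^2\lesssim Z_0^{-4}\lesssim m(t_1)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Propositions \ref{fields} and \ref{mom} give
\begin{equation}\label{aZ}
\dot a=-(1+o(1))\frac{Z^{-4}}{200},\qquad\dot Z=a^2\big(W+O(Z^{-3})\big).
\end{equation}
Hence $|a-1|+|\dot Z-W|\lesssim D^{-3}$. Together with Propositions \ref{bar} and \ref{wake}, this strictly improves \eqref{boot} for large $D$. Since the flow is continuous, \eqref{boot} holds for all $t\ge0$.

By \eqref{aZ}, $Z\approx D+t$, and $a$ decreases to a limit $a_\infty$, with
$$
a-a_\infty=(1+o(1))\frac{Z^{-3}}{600W}=(1+o(1))\frac{Z^{-3}}{80}.
$$
Thus $\dot Z=Wa_\infty^2+O(Z^{-3})$, and $Z=z_\infty+Wa_\infty^2t+O(Z^{-2})$ for some $z_\infty$. Taking $t=0$ gives the stated values of $a_\infty$ and $z_\infty$.

Let $\tilde H=(\xi-\one_{B(Z,a)})\one_{\{z\ge0.45Z\}}$, in the original variables. Propositions \ref{bar} and \ref{wake} give $\|\tilde H\|_{L^1}\lesssim Z^{-3}$ and $\|r^2\tilde H\|_{L^1}\lesssim Z^{-4}$. By \eqref{known}, $\|u[\tilde H]\|_{L^\infty}\lesssim Z^{-7/4}$. The vorticity in $\{z<0.45Z\}$ has bounded mass in $\RR^5$ and is supported in $\{r\lesssim Z\}$. So it induces a velocity $O(Z^{-3})$ in $\{z>Z_t/2\}$. Finally, replacing $B(Z,a)$ by $B(Z_t,a_\infty)$ changes the characteristic function by $O(Z^{-2})$ in $L^1$. As Hill's velocity is Lipschitz, it changes that velocity by $O(Z^{-2})$ in $L^\infty$. The theorem follows.
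\end{proof}

\end{document}
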